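\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{problem}{Problem}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EXPSPACE}{\mathrm{EXPSPACE}}
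\newcommand{\PSPACE}{\mathrm{PSPACE}}

\begin{document}

\title[The complexity of intersection homology]
{Intersection homology of real algebraic sets is EXPSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FF$ be a field of characteristic different from $2$. We prove that it is $\EXPSPACE$-complete to decide whether a given intersection homology group $\IH^p_i(X,\FF)$ of a compact semi-algebraic pseudomanifold $X$ is non-zero, when $X$ is described by a quantifier-free formula with integer coefficients. This holds for the two middle perversities, and more generally for every efficiently computable perversity whose slope stays away from $0$ and $1$. In the middle case the problem remains complete for oriented real algebraic Witt spaces defined by quadratic equations. Hence intersection homology cannot be computed in polynomial space, and it cannot be computed in singly exponential time unless $\mathrm{EXP}=\EXPSPACE$.

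The main step is to show that intersection homology simulates an unbounded number of quantifier alternations. From a formula with bounded quantifiers and strict inequalities we construct, in polynomial time, a compact real algebraic set whose intersection homology agrees, in a prescribed range of degrees, with the cohomology of the set defined by the formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\FF$ is a fixed field of characteristic different from $2$. It is the field of coefficients of all sheaves and of all homology and cohomology groups.

The homology of a singular space need not satisfy Poincar\'e duality. Goresky and MacPherson \cite{GM1,GM2} repaired this by introducing the intersection homology groups $\IH^p_i(X)$, which are now among the basic invariants of singular algebraic and semi-algebraic sets. These groups are invariant under homeomorphisms, but not under homotopy equivalences. In this paper we determine how hard it is to compute them from the equations of $X$.

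\subsection{Background and history}

A compact subset of $\R^k$ described by $s$ polynomials of degree at most $d$ can be triangulated with $(sd)^{2^{O(k)}}$ operations \cite{SS,BPR}. A central question of algorithmic semi-algebraic geometry asks which topological invariants can be computed in singly exponential time $(sd)^{k^{O(1)}}$ instead; see \cite{Basu-survey}. Such algorithms are known for emptiness, for the number of connected components and for the Euler characteristic \cite{BPR}, and for any fixed number of Betti numbers \cite{Basu-first}. Connectivity is decidable in polynomial space \cite{Canny}, and emptiness has recently been placed in the counting hierarchy \cite{Meiburg,OpenAI}. The known lower bounds for connectivity and for Betti numbers stop at $\PSPACE$-hardness \cite{Reif,BC}.

For intersection homology, no singly exponential algorithm and no obstruction to one seems to have been known. The groups can be read off from a triangulation, which gives a doubly exponential algorithm. Algorithms for Whitney stratifications \cite{Rannou,HLN} do not improve on this bound in general. The singly exponential methods for ordinary homology replace a set by a homotopy equivalent one, and so they lose the information that intersection homology records.

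We are concerned with the topological theory of Goresky and MacPherson. It should not be confused with the mod $2$ theories for real varieties in \cite{MP,Hone}, which are defined using the algebraic structure.

\subsection{Model of computation and statement of the problem}

We work in the Turing model. A polynomial is given by its list of monomials, with integer coefficients written in binary and exponents in unary. The classes $\mathrm{EXP}$ and $\EXPSPACE$ consist of the languages decidable in time, respectively in space, $2^{N^{O(1)}}$, where $N$ is the length of the input. Completeness refers to polynomial time many-one reductions.

\begin{definition}[Pseudomanifolds]
A locally closed semi-algebraic set $X$ is a \emph{pseudomanifold} of dimension $n$ if it has a closed semi-algebraic subset $\Sigma$ of dimension at most $n-2$ such that $X\setminus\Sigma$ is an $n$-manifold, dense in $X$. An \emph{orientation} of $X$ is an orientation of $X\setminus\Sigma$.
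\end{definition}

\begin{definition}[Perversities]
A \emph{perversity} is a function $p:\{2,3,\ldots\}\to\Z$ with $p(2)=0$ and $p(c+1)-p(c)\in\{0,1\}$. We call $p$ \emph{intermediate} if $p(c)$ is computable in time polynomial in $c$, and there is an integer $\kappa$ such that
\begin{equation}\label{eqn:kappa}
0<p(c+\kappa)-p(c)<\kappa\qquad\text{for all }c\ge2.
\end{equation}
\end{definition}

The middle perversities $\bar m(c)=\lfloor (c-2)/2\rfloor$ and $\bar n(c)=\lfloor (c-1)/2\rfloor$ are intermediate, with $\kappa=2$. So is $\lfloor\alpha(c-2)\rfloor$ for every rational $\alpha\in(0,1)$. For a fixed perversity $p$ we consider the following problem.

\begin{problem}\label{prob:IH}
Given an integer $i$ and a quantifier-free formula defining a set $X\subset\R^k$, decide whether $X$ is a compact pseudomanifold with $\IH^p_i(X)\neq0$.
\end{problem}

\section{New Results}

\subsection{The complexity of intersection homology}

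Our main result is the following classification. Witt spaces \cite{Siegel}, recalled in Section~\ref{subsec:deligne}, are the pseudomanifolds on which the two middle theories agree locally. On a compact oriented Witt space, middle intersection homology satisfies Poincar\'e duality.

\begin{theorem}\label{thm:main}
For every intermediate perversity $p$, Problem~\ref{prob:IH} is $\EXPSPACE$-complete. It remains $\EXPSPACE$-hard on the inputs that have all of the following properties:
\begin{enumerate}[1.]
\item $X$ is a compact oriented pseudomanifold, given as the real zero set of polynomials of degree at most $2$;
\item $\dim_\FF\IH^p_i(X)\le1$;
\item if $p$ is $\bar m$ or $\bar n$, then $X$ is a Witt space over $\FF$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $p$ be an intermediate perversity.
\begin{enumerate}[(a)]
\item There is $\eps>0$ such that Problem~\ref{prob:IH} cannot be decided in space $O(2^{N^\eps})$. In particular, it does not belong to $\PSPACE$.
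\item Problem~\ref{prob:IH} belongs to $\mathrm{EXP}$ if and only if $\mathrm{EXP}=\EXPSPACE$.
\end{enumerate}
\end{corollary}

Part (a) is unconditional. By (b), unless $\mathrm{EXP}=\EXPSPACE$, no algorithm computes intersection Betti numbers with $(sd)^{k^{O(1)}}\tau^{O(1)}$ bit operations, where $\tau$ bounds the bit size of the coefficients.

\subsection{Connections with quantifier alternation}

The lower bound comes from a general simulation theorem. A \emph{straight-line program} is a list of polynomials, each of which is a variable, the constant $1/2$, or the sum, difference or product of two earlier ones. It computes its last entry.

\begin{definition}[Min-max expressions]
A \emph{min-max expression} in the variables $x=(x_1,\ldots,x_k)$ has the form
\[
\varphi(x)=\mathop{Q_1}_{w_1\in[0,1]}\cdots\mathop{Q_r}_{w_r\in[0,1]}\psi(x,w_1,\ldots,w_r),\qquad Q_i\in\{\min,\max\},
\]
where $\psi$ is given by a straight-line program. Its \emph{size} is $k+r$ plus the length of the program. It defines a continuous semi-algebraic function on $\R^k$, and we put
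\[
S(\varphi)=\{x\in(-1,1)^k\mid\varphi(x)>0\}.
\]
\end{definition}

Reading $\max$ as $\exists$ and $\min$ as $\forall$ turns the condition $\varphi(x)>0$ into a first-order formula. Since $\max(a,b)=\max_{w\in[0,1]}(wa+(1-w)b)$, and similarly for $\min$, the quantifier-free part may be any positive Boolean combination of strict inequalities. There is no bound on the number of alternations.

\begin{theorem}\label{thm:simulation}
Let $p$ be an intermediate perversity. There is a polynomial time algorithm that takes a min-max expression $\varphi$ in $k$ variables, and outputs an integer $m$ and integer polynomials of degree at most $2$, whose real zero set $X$ has the following properties:
\begin{enumerate}[1.]
\item $X$ is a compact oriented pseudomanifold;
\item $\IH^p_{m-j}(X)\cong\HH^j(S(\varphi))$ for $0\le j\le k$;
\item if $p$ is $\bar m$ or $\bar n$, then $X$ is a Witt space over $\FF$.
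\end{enumerate}
\end{theorem}

\subsection{Comparison with the real Toda theorem}

The closest earlier result is the real analogue of Toda's theorem, due to Basu and Zell \cite{BZ}. It reduces the truth of compact sentences with a \emph{fixed} number of alternations to the computation of ordinary Betti numbers. They remove a block of quantifiers by taking the fibred join of many copies of a set. This multiplies the size of the description, so the reduction is polynomial only for boundedly many blocks. We remove a quantifier by taking the fibred join of \emph{one} copy of a set with a sphere, and the size grows additively. The work of the other copies is done by the truncation in the cone formula for intersection homology.

We use several further ideas from the literature. Detecting a universal quantifier by the top cohomology of a sphere is taken from \cite{BZ}. Basu \cite{Basu-sheaves} treats direct images and truncations of constructible sheaves as analogues of quantifiers, and proves singly exponential bounds at each fixed level of the resulting hierarchy. Encoding a function by the constant sheaf on its epigraph is standard in microlocal sheaf theory \cite{Tamarkin,KS2}. Formula \eqref{eqn:reuse} below is a Lipschitz version of the familiar device for using a subformula twice while writing it once \cite{FR,DH}. Configuration graphs of Turing machines are realized as semi-algebraic sets in \cite{Reif,BC}. The upper bound in Theorem~\ref{thm:main} is an assembly of known algorithms, in the spirit of \cite{BKR,KY}.

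Section~\ref{sec:prelim} collects the facts about sheaves that we need, and introduces the objects on which our algorithm operates. The proofs are in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some notation}

\begin{notation}[Sheaves]
For a locally closed semi-algebraic set $X$, let $\D(X)$ be the bounded derived category of semi-algebraically constructible sheaves on $X$. We write $\cH^j$ for cohomology sheaves, and $\tau_{\le j},\tau_{>j}$ for the ordinary truncations. The notation $K\in\D^{\le j}$ means that $\cH^l(K)=0$ for $l>j$, and $\D^{\ge j}$ is defined similarly. For a locally closed subset $W$, the sheaf $\FF_W$ is the constant sheaf on $W$ extended by zero. The inclusion of a point $x$ is denoted by $i_x$.
\end{notation}

We use proper base change and the projection formula freely. In particular, if $\pi$ is proper with fibres of dimension at most one, then $R\pi_*$ maps $\D^{\le j}$ into $\D^{\le j+1}$.

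\begin{notation}[Bases]
Fix $k$. For integers $i\ge0$ and $T\ge1$ we put
\[
B(i,T)=(-1,1)^k\times(\Sp^1)^i\times(-T,T)\subset\R^{k+2i+1},
\]
where $\Sp^a$ is the unit sphere in $\R^{a+1}$. We call such a manifold a \emph{base}, give it its flat metric, and denote its dimension by $\beta$. Its points are written $(b,t)$ with $t\in(-T,T)$, and its covectors are written $(\xi,\zeta)$ accordingly.

A \emph{height function} is a continuous semi-algebraic function $\varphi(b)$ with $|\varphi|<1$. It gives two sheaves on the base, $\FF_{\{t>\varphi\}}$ and $\FF_{\{t\le\varphi\}}$.
\end{notation}

\subsection{The Deligne complex}\label{subsec:deligne}

Let $X$ be a pseudomanifold of dimension $n$. Let $P_X\in\D^{\ge0}(X)$ be its Deligne complex for the perversity $p$, normalized to be the constant sheaf in degree $0$ on the manifold part. The following facts are proved in \cite{GM2} and \cite[Chapter V]{Borel}.

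\begin{enumerate}[(D1)]
\item Let $K\in\D^{\ge0}(X)$ be constructible for a semi-algebraic Whitney stratification, and equal to the constant sheaf $\FF$ outside the strata of codimension at least $2$. Then $K\cong P_X$ if and only if
\begin{equation}\label{eqn:axioms}
i_x^*K\in\D^{\le p(c)}\qquad\text{and}\qquad i_x^!K\in\D^{\ge n-c+p(c)+2}
\end{equation}
for every point $x$ of every stratum of codimension $c\ge2$. The isomorphism extending the identity of the constant sheaf is unique, and $P_X$ does not depend on the stratification.
\item The complex $P_X$ is compatible with pull-back along open embeddings, covering maps, and projections $X\times M\to X$ with $M$ a manifold.
\item If $X$ is compact and oriented, then $\HH^j(X,P_X)\cong\IH^p_{n-j}(X)$.
\end{enumerate}

The space $X$ is a \emph{Witt space} over $\FF$ if its Deligne complex for $\bar m$ also satisfies \eqref{eqn:axioms} for $\bar n$. This is equivalent to Siegel's condition on links \cite[\S5.6]{GM2}. The property is local, and it is preserved by products with manifolds.

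Suppose that a finite group $\Gamma$ acts semi-algebraically on $X$. Deligne's construction is functorial, so $P_X$ is $\Gamma$-equivariant. Our groups will be of the form $(\Z/2)^l$. Since $2$ is invertible in $\FF$, the direct image of $P_X$ under a $\Gamma$-invariant map is the direct sum of its isotypic components, and passing to the invariant component $(\cdot)^\Gamma$ is exact.

\subsection{One-sided complexes}

We write $\MS(K)$ for the microsupport of $K$ \cite[Chapter V]{KS}.

\begin{definition}
A complex $K$ on a base is \emph{positive} if $\MS(K)\subset\{|\xi|\le\Lambda\zeta\}$ for some constant $\Lambda>0$. It is \emph{negative} if $\MS(K)\subset\{|\xi|\le-\Lambda\zeta\}$ for some $\Lambda>0$. In either case it is \emph{one-sided}.
\end{definition}

The next lemma will allow us to verify \eqref{eqn:axioms} without knowing a stratification.

\begin{lemma}\label{lem:one-sided}
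The following statements hold for positive complexes, and likewise for negative ones.
\begin{enumerate}[(a)]
\item Positivity is preserved by shifts, by cones, and by direct image along a circle factor of the base. It is also preserved by $K\mapsto R\pi_*\mu^*K$, where $\pi:B'\times\Sp^a\to B'$ is the projection and $\mu:B'\times\Sp^a\to B$ has the form $\mu(b,t,u)=(b,t+\theta(u))$ with $\theta$ a polynomial.
\item The cohomology sheaves and the truncations of a positive complex are positive.
\item If $K\in\D^{\ge j}$ is positive, then $i_x^!K\in\D^{\ge j+\beta}$ at every point $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the bounds for the microsupport of a cone, of a proper direct image, and of an inverse image under a submersion \cite[Propositions 5.1.3, 5.4.4, 5.4.5]{KS}. For the last assertion, note that $\mu$ pulls $(\xi,\zeta)$ back to $(\xi,\zeta,\zeta\,d\theta)$.

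Part (b) is local. The cone $\{|\xi|\le\Lambda\zeta\}$ is an intersection of closed half-spaces, so it suffices to treat one half-space $\{\langle\cdot,v\rangle\ge0\}$. A point has a neighbourhood that is the product of a ball with an interval parallel to $v$. Identify each factor with a vector space, keeping the direction of the interval. The half-space then becomes the polar cone of a half-line. On a vector space, a complex has its microsupport in the polar of a given closed convex proper cone if and only if all its cohomology sheaves do \cite[\S1.2]{KS2}; see also \cite[Proposition 5.2.3]{KS}. This proves the claim for cohomology sheaves, and the claim for truncations follows from (a).

For (c), by (b) we may assume that $K$ is a sheaf $\cF$ and $j=0$. Let $x=(b,t_0)$, and let $\iota$ be the inclusion of the line $\{b\}\times(-T,T)$. The conormal bundle $\{\zeta=0\}$ of this line meets $\MS(\cF)$ only in the zero section. By \cite[Proposition 5.4.13]{KS},
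\[
\iota^!\cF\cong\iota^*\cF[1-\beta]\qquad\text{and}\qquad\MS(\iota^*\cF)\subset\{\zeta\ge0\}.
\]
As $-dt\notin\MS(\iota^*\cF)$, the sheaf $\iota^*\cF$ has no non-zero germ at $t_0$ supported in $\{t\le t_0\}$. In particular it has no non-zero section supported at $t_0$, so its costalk at $t_0$ lies in $\D^{\ge1}$. Hence $i_x^!\cF\in\D^{\ge\beta}$.
\end{proof}

\subsection{Representations of sheaves by quadratic systems}

From now on $p$ is a fixed intermediate perversity.

\begin{definition}[Quadratic systems]\label{def:system}
A \emph{system} over a base $B$ consists of an integer $R$ and finitely many integer polynomials of degree at most $2$. Their variables include the coordinates of $B$, which we call \emph{base variables}. Some of the other variables are designated as \emph{sign variables}. A sign variable $s$ may occur only in the monomial $s^2$.

Let $X$ be the set of real zeros whose base coordinates lie in $B$, and let $f:X\to B$ be the projection. Let $\Gamma$ be the group generated by the sign changes $s\mapsto-s$. We require the following.
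\begin{enumerate}[(S1)]
\item The map $f$ is proper and surjective, and all coordinates are bounded by $R$ in absolute value on $X$.
\item The set $X$ is a pseudomanifold of dimension $n>\beta$, and it has an orientation that is reversed by each sign change. If $p=\bar m$, then $X$ is a Witt space.
\item For one distinguished sign variable $v$, each of the two eigen-summands of $G=Rf_*P_X$ under $v\mapsto-v$ is one-sided.
\end{enumerate}
\end{definition}

\begin{definition}[Level and gap]
Let $K\in\D(B)$ have cohomology only in degrees $0$ and $1$. A system \emph{represents $K$ at level $e$ with gap $g\ge1$} if
\[
\tau_{>e-g}\,G^\Gamma\cong K[-e].
\]
Its \emph{defect} is $\Delta=e-p(n+1-\beta)$. It is \emph{tuned} if $n+1-\beta$ is the least integer $c$ with $p(c)=e$.
\end{definition}

Thus $K$ is the top part of $G^\Gamma$, and we keep no information about the degrees up to $e-g$. A representation with gap $g$ is also one with any smaller positive gap. The numbers $n,e,g$ are stored with the system.

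\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:simulation}}\label{sec:proofs}

\subsection{Outline of the proofs}

\begin{enumerate}[Step 1.]
\item We define operations on systems. The direct image along a circle turns the sheaves of a height function into two-term complexes. One cohomology sheaf of such a complex encodes the maximum or the minimum of the function over the circle. To isolate this sheaf we attach cones to the fibres of $f$. The Deligne complex then truncates $G$ in a degree fixed by the perversity and by the dimension of the fibres. Products with spheres move this degree to the place where we need it.
\item We apply these operations once for each quantifier. We then remove the group $\Gamma$ by a Borel construction, and compactify. This proves Theorem~\ref{thm:simulation}.
\item We describe a neighbourhood of the configuration graph of an exponential space machine by a min-max expression of polynomial size. This gives the lower bound in Theorem~\ref{thm:main}.
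\item We check that a triangulation, and the linear algebra on it, can be computed in exponential space.
\end{enumerate}

\subsection{Implementing Step 1: operations on systems}

We regard a polynomial $\psi(x,w_1,\ldots,w_r)$ as a function on $(-1,1)^k\times(\Sp^1)^r$, by letting $w_i$ be the square of the first coordinate of the $i$-th circle.

\begin{lemma}[Initial system]\label{lem:initial}
Given a straight-line program for $\psi$ and integers $T\ge1$, $g\ge2$, one can compute a system over $B(r,T)$ that represents $\FF_{\{t>\eps\psi\}}$ at level $g$ with gap $g$, and has $n-\beta=g+1$. Here $\eps>0$ is a constant with $|\eps\psi|<1$. The running time is polynomial in $k$, $r$, $g$, $\log T$ and the length of the program.
\end{lemma}

\begin{proof}
Let $\psi_1,\ldots,\psi_l=\psi$ be a program in the base variables. By induction $|\psi_j|\le2^{2^j}$ on the base. The equations $2\eps_0=1$ and $\eps_{j+1}=\eps_j^2$ define the constant $\eps=\eps_{l+1}=2^{-2^{l+1}}$. Introduce a variable $\gamma_j$ for each $\eps\psi_j$. According to the type of the instruction, it is determined by
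\[
\gamma_j=\eps z\ \ (z\text{ a base variable}),\qquad2\gamma_j=\eps,\qquad\gamma_j=\gamma_a\pm\gamma_{a'},\qquad\text{or}\qquad\eps\gamma_j=\gamma_a\gamma_{a'}.
\]
Add variables $u\in\R^{g+1}$, sign variables $v,v'$, and the equations
\[
v^2=|u|^2-t+\gamma_l,\qquad|u|^2+v'^2=T+2.
\]
Condition (S1) holds with $R=T+2$. Solving for $t$ identifies $X$ with an open subset of $(-1,1)^k\times(\Sp^1)^r\times\Sp^{g+1}\times\R$. This gives (S2) and the value of $n$, and shows that $P_X=\FF_X$.

Put $\rho=|u|^2-t+\eps\psi$, a function without critical points on the product of $B$ with the sphere $\{|u|^2+v'^2=T+2\}$. The direct image of $\FF_X$ on this product is $\FF_{\{\rho\ge0\}}\oplus\FF_{\{\rho>0\}}$, and these are the eigen-summands for $v$. Their microsupports consist of non-negative, respectively non-positive, multiples of $d\rho$ \cite[Proposition 5.3.3]{KS}. Since $d\psi$ is bounded, their direct images on $B$ are one-sided. This is (S3).

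Finally, $G^\Gamma$ is the direct image of the constant sheaf on
\[
X/\Gamma=\{(b,t,u)\mid t-\eps\psi(b)\le|u|^2\le T+2\}.
\]
This set is the product of $B$ with a closed ball, minus a trivial bundle of open $(g+1)$-balls over $\{t>\eps\psi\}$. Hence the only non-zero cohomology sheaves of $G^\Gamma$ are $\cH^0=\FF_B$ and $\cH^g=\FF_{\{t>\eps\psi\}}$.
\end{proof}

\begin{lemma}[Exchange]\label{lem:exchange}
Let $\varphi$ be a height function. Suppose that a system over $B(i,3T)$ represents one of the sheaves $\FF_{\{t>\varphi\}}$, $\FF_{\{t\le\varphi\}}$ at level $e$ with gap $g\ge2$. Then one can write down a system over $B(i,T)$ that represents the other one with gap $g-1$. Its dimension is $n+g+1$, and its level is $e+g+1$ in the first case and $e+g$ in the second.
\end{lemma}

\begin{proof}
Let $\cF$ be the given sheaf. Put $\omega=0$ if $\cF=\FF_{\{t>\varphi\}}$, and $\omega=1$ otherwise. Rename the old variable $t$ as $t'$. Add a new base variable $t$, variables $u=(u_0,\ldots,u_{g+1})$ of which $u_0$ is a sign variable, and the equations
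\[
|u|^2=1,\qquad t'=t+2T(u_0^2-\omega).
\]
If $|t|<T$, then $|t'|<3T$. So the new set $X'$ is the pull-back of $X$ along the submersion $\mu:B(i,T)\times\Sp^{g+1}\to B(i,3T)$ given by $(b,t,u)\mapsto(b,t')$. It is an open subset of $X\times\Sp^{g+1}$, and its direct image complex is $G'=R\pi_*\mu^*G$. Conditions (S1)--(S3) follow from (D2) and Lemma~\ref{lem:one-sided}(a).

Consider the map $\sigma=u_0^2:\Sp^{g+1}\to[0,1]$. Let $L$ be the part of $R\sigma_*\FF$ that is invariant under $u_0\mapsto-u_0$. It is the direct image of the constant sheaf on a hemisphere, so its non-zero cohomology sheaves are $\cH^0(L)=\FF_{[0,1]}$ and $\cH^g(L)=\FF_{[0,1)}$. The maps $\mu$ and $\pi$ factor through maps $\bar\mu$ and $\bar\pi$ defined on $B(i,T)\times[0,1]$, and the invariant part of $G'$ is
\[
R\bar\pi_*(\bar\mu^*G^\Gamma\otimes L).
\]
The tensor product has the sheaf $\bar\mu^*\cF\otimes\FF_{[0,1)}=\FF_W$ in degree $e+g$. All its other cohomology sheaves lie in degrees at most $e$, and contribute to the direct image only in degrees at most $e+1$. It remains to compute $R\bar\pi_*\FF_W$, whose stalks are the compactly supported cohomology groups of the fibres of $W$. Recall that these vanish for a half-open interval.

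Let $\omega=0$. Then $W=\{\sigma<1,\ t+2T\sigma>\varphi\}$. Over the open set $\{t>\varphi\}$ the fibre is $[0,1)$. Over the closed set $\{t\le\varphi\}$, the set $W$ is a trivial bundle of open intervals, which are non-empty because $t+2T>1>\varphi$. So $R\bar\pi_*\FF_W=\FF_{\{t\le\varphi\}}[-1]$.

Let $\omega=1$. Then $W=\{\sigma<1,\ \sigma\le1-(t-\varphi)/(2T)\}$. Over $\{t\le\varphi\}$ the fibre is $[0,1)$. Over $\{t>\varphi\}$, the set $W$ is a trivial bundle of closed intervals, because $0<t-\varphi<2T$. So $R\bar\pi_*\FF_W=\FF_{\{t>\varphi\}}$.
\end{proof}

\begin{lemma}[Projection]\label{lem:projection}
Let $\pi:B(i,T)\to B(i-1,T)$ forget the last circle. Suppose that a system over $B(i,T)$ represents a sheaf $\cF$ at level $e$ with gap $g\ge2$. After adding the equation of that circle, it becomes a system over $B(i-1,T)$ that represents $R\pi_*\cF$ at level $e$ with gap $g-1$. Moreover, for a height function $\varphi$,
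\[
\cH^0\bigl(R\pi_*\FF_{\{t>\varphi\}}\bigr)=\FF_{\{t>\max\varphi\}},\qquad
\cH^1\bigl(R\pi_*\FF_{\{t\le\varphi\}}\bigr)=\FF_{\{t\le\min\varphi\}},
\]
where the extrema are taken over the circle.
\end{lemma}

\begin{proof}
The set $X$ is unchanged, and $G$ is replaced by $R\pi_*G$. Condition (S3) follows from Lemma~\ref{lem:one-sided}(a). The assertion about the gap follows from $R\pi_*\tau_{\le e-g}G^\Gamma\in\D^{\le e-g+1}$.

The sheaf $\pi_*\FF_{\{t>\varphi\}}$ is a subsheaf of the constant sheaf $\pi_*\FF$. Its stalk at $(b,t)$ is $\HH^0_c$ of the open subset of the circle where $t>\varphi$. This is non-zero exactly when that subset is the whole circle. Similarly, $R^1\pi_*\FF_{\{t\le\varphi\}}$ is a quotient of the constant sheaf $R^1\pi_*\FF$. Its stalk is $\HH^1$ of the closed subset where $t\le\varphi$, which is non-zero exactly when that subset is the whole circle.
\end{proof}

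\begin{lemma}[Tuning]\label{lem:tuning}
A system representing $K$ with gap $g$ and defect $\Delta$ can be turned into a tuned system representing $K$ with gap $g$, by adding two equations and $O(|\Delta|+g)$ variables. The implied constant depends only on $\kappa$.
\end{lemma}

\begin{proof}
First replace $X$ by $X\times\Sp^a$, where $a=\kappa(|\Delta|+g+1)$, without adding sign variables. Then $G^\Gamma$ becomes $G^\Gamma\oplus G^\Gamma[-a]$. The first summand lies in $\D^{\le e+1}\subset\D^{\le e+a-g}$. So $K$ is now represented at level $e+a$ with gap $g$. By \eqref{eqn:kappa}, the number $p(n+1-\beta)$ has grown by at most $a-a/\kappa$. The new defect $\Delta'$ therefore satisfies $0<\Delta'\le|\Delta|+a$.

Next multiply by a sphere $\Sp^{a'}$, one of whose coordinates is a sign variable. The part of $\HH^*(\Sp^{a'})$ invariant under a reflection is $\FF$ in degree $0$. So the dimension grows by $a'$, while the invariant complex and the level are unchanged. Choose the least $a'$ for which the defect becomes $0$. It exists because $p$ grows in steps of at most one, and $1\le a'\le\kappa\Delta'$ by \eqref{eqn:kappa}. The resulting system is tuned. Both products clearly preserve (S1)--(S3).
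\end{proof}

The following proposition is the heart of the construction.

\begin{proposition}[Truncation]\label{prop:truncation}
Suppose that a tuned system over $B$ represents $K$ at level $e$ with gap $g$. Then one can write down
\begin{enumerate}[(a)]
\item a system over $B$ of dimension $n+1$ that represents $\cH^0(K)$ at level $e$ with gap $g$;
\item a system over $B$ of dimension $n+g+1$ that represents $\cH^1(K)$ at level $e+g+2$ with gap $g$.
\end{enumerate}
In both cases the numbers of variables and of equations grow by $O(\beta+g)$. The new bound is $R'=\nu R+1$, where $\nu$ is the old number of variables.
\end{proposition}

\begin{proof}
Put $a=1$ in case (a), and $a=g+1$ in case (b).

\emph{The equations.} The new system has the base variables, a variable $y_j$ for each of the $\nu$ old variables (including the base ones), and further variables $h,s,z$ and $u\in\R^a$. For an old polynomial $Q$, let $\widehat Q(h,y)=h^2Q(y/h)$, which is a quadratic form. The new equations are
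\begin{gather*}
h=s^2,\qquad h+|u|^2=1,\qquad|y|^2+z^2=R'^2h^2,\\
\widehat Q(h,y)=0\ \text{ for each old }Q,\qquad y_j=h\,x_j\ \text{ for each base variable }x_j.
\end{gather*}
The sign variables are $s$, $z$, the variables $y_j$ that correspond to old sign variables, and, in case (a) only, $u$. The distinguished one corresponds to $v$. Let $Y$, $\Gamma_Y$ and $G_Y$ be the resulting set, group and direct image complex.

\emph{The space.} If $h>0$, then $y/h$ is a point of $X$ with the same image in $B$. Both $s$ and $z$ are then non-zero, and are determined up to sign by this point and $u$. If $h=0$, then $y=0$, $s=z=0$ and $|u|=1$. Let $\widetilde X=X\times\{\pm1\}^2$, where the second factor records the signs of $s$ and $z$, and let $E$ be the closed unit ball of $\R^a$. We obtain a continuous surjection over $B$,
\[
\gamma:\widetilde X\times E\longrightarrow Y.
\]
It is proper, and so is $Y\to B$, because $\widetilde X\times E\to B$ is proper. The map $\gamma$ identifies $\widetilde X\times\operatorname{int}E$ with the open set $U=\{h>0\}$. It maps $\widetilde X\times\Sp^{a-1}$ onto $Z=\{h=0\}=B\times\Sp^{a-1}$ by means of $f$.

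Thus $U$ is dense, $\dim Y=n+a$, and $Z$ has codimension
\[
c_0=n+1-\beta\ge2.
\]
Hence $Y$ is a pseudomanifold. Give the two points of each factor $\{\pm1\}$ opposite orientations. The product orientation of $U$ is then reversed by each sign change. This proves (S1), and (S2) apart from the Witt condition.

\emph{The Deligne complex.} Let $j:U\to Y$ and $\iota:Z\to Y$ be the inclusions, and let $\pr:Z\to B$ be the projection. The direct image of $P_{\widetilde X}$ on $B$ is $\widetilde G=G\otimes\HH^0(\{\pm1\}^2)$. Its part invariant under $\Gamma\times(\Z/2)^2$ is $G^\Gamma$. By (D2) we have $Rj_*P_U=R\gamma_*(P_{\widetilde X}\boxtimes\FF_E)$, so proper base change gives
\[
\iota^*Rj_*P_U=\pr^*\widetilde G.
\]
Define an equivariant complex $P$ on $Y$ by the triangle
\[
P\longrightarrow Rj_*P_U\longrightarrow\iota_*\pr^*\tau_{>e}\widetilde G\xrightarrow{+1}.
\]
Since $\iota^!Rj_*=0$, it satisfies
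\begin{equation}\label{eqn:P}
j^*P=P_U,\qquad\iota^*P=\pr^*\tau_{\le e}\widetilde G,\qquad\iota^!P=(\pr^*\tau_{>e}\widetilde G)[-1].
\end{equation}

We claim that $P=P_Y$. Choose a Whitney stratification for which $P$ is constructible and $Z$ is a union of strata. Conditions \eqref{eqn:axioms} hold on $U$. Let $x\in Z$ lie in a stratum of codimension $c$, so that $c\ge c_0$. The system is tuned, so $e=p(c_0)\le p(c)$. By \eqref{eqn:P} this gives the condition on the stalk at $x$.

By (S3) and Lemma~\ref{lem:one-sided}(b), the complex $\tau_{>e}\widetilde G$ is a direct sum of one-sided complexes. By Lemma~\ref{lem:one-sided}(c), its costalks lie in $\D^{\ge e+1+\beta}$. Pulling back along $\pr$ raises the degrees of costalks by $a-1$. Since $\beta+a-1=\dim Y-c_0$, we get
\[
i_x^!P\in\D^{\ge\dim Y-c_0+p(c_0)+2}.
\]
The function $p(c)-c$ is non-increasing, so the condition on the costalk holds as well. The claim now follows from (D1).

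If $p=\bar m$, then $c_0=2e+2$ because the system is tuned. Hence also $\bar n(c_0)=e$. As $U$ is a Witt space, the same argument verifies \eqref{eqn:axioms} for $\bar n$. So $Y$ is a Witt space.

\emph{The direct image.} Push the two attaching triangles of the decomposition $Y=U\sqcup Z$ forward to $B$. By \eqref{eqn:P} we obtain equivariant triangles
\begin{gather}
\widetilde G\otimes\HH^*_c(\operatorname{int}E)\longrightarrow G_Y\longrightarrow\tau_{\le e}\widetilde G\otimes\HH^*(\Sp^{a-1})\xrightarrow{+1},\label{eqn:tri1}\\
(\tau_{>e}\widetilde G)[-1]\otimes\HH^*(\Sp^{a-1})\longrightarrow G_Y\longrightarrow\widetilde G\xrightarrow{+1}.\label{eqn:tri2}
\end{gather}
Condition (S3) follows from \eqref{eqn:tri1} and Lemma~\ref{lem:one-sided}, applied to each eigen-summand separately.

In case (a), the reflection $u\mapsto-u$ acts by $-1$ on $\HH^*_c(\operatorname{int}E)$ and exchanges the two points of $\Sp^0$. Taking invariants in \eqref{eqn:tri1} gives $G_Y^{\Gamma_Y}\cong\tau_{\le e}G^\Gamma$, which is the assertion.

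In case (b), the invariant part of the first term of \eqref{eqn:tri2} is
\[
\cH^1(K)[-e-2]\ \oplus\ \cH^1(K)[-e-g-2].
\]
The invariant part of the third term is $G^\Gamma\in\D^{\le e+1}$. Therefore $\tau_{>e+2}\,G_Y^{\Gamma_Y}\cong\cH^1(K)[-e-g-2]$, as required.
\end{proof}

\subsection{Implementing Step 2: proof of Theorem~\ref{thm:simulation}}

For $p=\bar n$ we run the algorithm for $\bar m$. Its output is a Witt space, on which the two theories agree. So we assume $p\neq\bar n$.

Let $\varphi=Q_1\cdots Q_r\psi$ be the given expression, and let $\eps$ be the constant of Lemma~\ref{lem:initial}. Define height functions by $\varphi_r=\eps\psi$ and $\varphi_{i-1}=Q_i\varphi_i$, where the extremum is taken over the $i$-th circle. Then $\varphi_0=\eps\varphi$ on $(-1,1)^k$.

\begin{algorithm}[Simulation of quantifiers]\label{alg:main}
\mbox{}

\noindent\textbf{Input:} A min-max expression $\varphi$ with $k$ variables and $r$ quantifiers.

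\noindent\textbf{Output:} Quadratic equations and an integer $m$, as in Theorem~\ref{thm:simulation}.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item Apply Lemma~\ref{lem:initial} with $T=3^{r+1}$ and gap $g_0=2r+k+3$.
\item For $i=r,r-1,\ldots,1$ do the following.
\begin{enumerate}[(i)]
\item Using Lemma~\ref{lem:exchange} if necessary, arrange that the system represents $\FF_{\{t>\varphi_i\}}$ if $Q_i=\max$, and $\FF_{\{t\le\varphi_i\}}$ if $Q_i=\min$.
\item Apply Lemma~\ref{lem:projection}, and then Lemma~\ref{lem:tuning}.
\item Apply Proposition~\ref{prop:truncation}(a) if $Q_i=\max$, and Proposition~\ref{prop:truncation}(b) if $Q_i=\min$.
\end{enumerate}
\item Using Lemma~\ref{lem:exchange} if necessary, arrange that the system represents $\FF_{\{t\le\varphi_0\}}$. Let $e$ be its level.
\item For each $\rho\in\{1-x_1^2,\ldots,1-x_k^2,\,t-t^2\}$, add variables $q,q'$, a sign variable $s$, and the equations $q=\rho$, $qq'=1$, $q'=s^2$. Call the full real zero set $X_1$.
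\item Put $d=2(e+k+1)$. Replace each sign variable $s$ by a vector $W_s\in\R^{d+1}$ and a symmetric matrix $\Pi_s$ of size $d+1$. Substitute $|W_s|^2$ for $s^2$, and add the equations
\[
\Pi_s^2=\Pi_s,\qquad\operatorname{tr}\Pi_s=1,\qquad\Pi_sW_s=W_s.
\]
Call the zero set $X_2$.
\item Let $a\ge1$ be least such that $n=\dim X_2+a$ is even and $p(n)\ge e+k$. Add $a$ unconstrained variables, so that the zero set becomes $X_3=X_2\times\R^a$.
\item Output $m=n-e$, the equation $|y|^2+h^2=h$, and the equations $\widehat Q(h,y)=0$, where $Q$ runs over the polynomials defining $X_3$ and $\widehat Q(h,y)=h^2Q(y/h)$.
\end{enumerate}

\noindent\textbf{Complexity:} Polynomial in the size of $\varphi$.
\end{algorithm}

\begin{proof}[Proof of correctness of Algorithm~\ref{alg:main}]
By Lemma~\ref{lem:projection} and Proposition~\ref{prop:truncation}, after round $i$ of Line 2 the system represents $\FF_{\{t>\varphi_{i-1}\}}$ or $\FF_{\{t\le\varphi_{i-1}\}}$. Lemma~\ref{lem:exchange} is used at most $r+1$ times, and Lemma~\ref{lem:projection} is used $r$ times. So $T$ remains a positive integer, and after Line 3 the gap is at least $g_0-2r-1=k+2$.

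The equations of Line 4 force $(x,t)$ to lie in $V=(-1,1)^k\times(0,1)$. Thus $X_1=f^{-1}(V)\times\{\pm1\}^{k+1}$. It satisfies (S2). Let $\Gamma_1$ be its group of sign changes. Then
\[
\HH^*(X_1,P_{X_1})^{\Gamma_1}=\HH^*(V,G^\Gamma).
\]
The manifold $V$ has dimension $k+1$, so the complex $\tau_{\le e-k-2}G^\Gamma$ has no cohomology on $V$ in degrees $e$ and above. Hence, for $j\ge0$,
\begin{equation}\label{eqn:X1}
\HH^{e+j}(X_1,P_{X_1})^{\Gamma_1}\cong\HH^j\bigl(\{(x,t)\in V\mid t\le\varphi_0(x)\}\bigr)\cong\HH^j(S(\varphi)).
\end{equation}
The last isomorphism holds because the set in the middle is homeomorphic to $S(\varphi)\times(0,1]$.

Take one sphere $\Sp^d$ for each sign variable $s$, with points $\omega_s$. Let the sign change of $s$ act on that sphere antipodally. The action of $\Gamma_1$ on $X_1\times\prod_s\Sp^d$ is then free. The formulas $W_s=s\,\omega_s$ and $\Pi_s=\omega_s\omega_s^{\mathsf T}$ identify the quotient with $X_2$. As $d$ is even, each generator reverses the orientation of $X_1$ and that of one sphere. So $X_2$ is an oriented pseudomanifold. By (D2) and the K\"unneth formula,
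\begin{equation}\label{eqn:X2}
\HH^l(X_3,P_{X_3})\cong\HH^l(X_2,P_{X_2})\cong\HH^l(X_1,P_{X_1})^{\Gamma_1}\qquad\text{for }l<d.
\end{equation}

Let $X$ be the zero set of the output. The map $(h,y)\mapsto y/h$ is a stereographic projection of the sphere $|y|^2+h^2=h$ from the origin. It identifies $X\setminus\{0\}$ with $X_3$, which is closed and unbounded. So $X$ is the one-point compactification of $X_3$, and is a compact oriented pseudomanifold of dimension $n$. Treat the origin as a stratum of codimension $n$. By \eqref{eqn:axioms}, the costalk of $P_X$ there lies in $\D^{\ge p(n)+2}$. Therefore
\begin{equation}\label{eqn:X3}
\HH^l(X,P_X)\cong\HH^l(X_3,P_{X_3})\qquad\text{for }l\le p(n).
\end{equation}
Combining \eqref{eqn:X1}, \eqref{eqn:X2}, \eqref{eqn:X3} and (D3) gives $\IH^p_{n-e-j}(X)\cong\HH^j(S(\varphi))$ for $0\le j\le k$.

If $p=\bar m$, then $X_1$, $X_2$ and $X_3$ are Witt spaces. Since $n$ is even, $\bar m(n)=\bar n(n)$, so conditions \eqref{eqn:axioms} at the origin are the same for both perversities. Thus $X$ is a Witt space.
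\end{proof}

\begin{proof}[Complexity analysis of Algorithm~\ref{alg:main}]
The defect is between $0$ and $g_0$ after Line 1, and it is $0$ after each tuning. An exchange, a projection or a truncation changes each of $e$ and $n-\beta$ by at most $g_0+2$. At most three of these operations occur between Line 1 or a tuning and the next tuning. So every call to Lemma~\ref{lem:tuning} has $|\Delta|=O(g_0)$.

Since also $\beta=O(g_0)$, each round of Line 2 adds $O(g_0)$ variables and equations. Hence the number $\nu$ of variables, the dimension and the level are polynomially bounded. Each round increases $\log R$ by $O(\log\nu)$, and all coefficients are $O(R^2)$. Lines 4--7 are executed once and increase the size polynomially; in Line 6 we have $a\le\kappa(e+k)+3$ by \eqref{eqn:kappa}. The perversity is evaluated only at polynomially bounded arguments. This completes the proof of Theorem~\ref{thm:simulation}.
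\end{proof}

\subsection{Implementing Step 3: encoding exponential space}

\begin{proposition}\label{prop:machine}
Let $\mathcal L\in\EXPSPACE$. From an input word one can compute, in polynomial time, a min-max expression $\varphi$ in three variables such that $\dim\HH^1(S(\varphi))$ is $1$ if the word belongs to $\mathcal L$, and $0$ otherwise.
\end{proposition}

\begin{proof}
In this proof, norms, distances and Lipschitz constants refer to the maximum norm. Quantifiers in distinct variables can be pulled out of sums, and past non-negative factors. Min-max expressions are therefore closed under sums, negation, binary $\min$ and $\max$, multiplication by a fixed positive integer, substitution of polynomials for the free variables, and further quantification over $[0,1]$. When the number of free variables is bounded, the size of the result is the sum of the sizes of the ingredients plus $O(1)$.

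\emph{The graph.} Choose a deterministic one-tape machine deciding $\mathcal L$ that stays within the cells $2,\ldots,L-1$. Here $L=2^\ell$, and $\ell$ is a polynomial in the length of the input. We may assume that before accepting it erases its tape and returns to cell $2$, and that a halting configuration is its own successor.

Encode configurations in the usual way as words of length $L$ over an alphabet $A=\{0,\ldots,M-1\}$, where $M$ is a fixed power of $2$ and $0$ is a blank cell. Call a word $b\in A^L$ \emph{admissible} if $b_1=b_L=0$. There is a local rule $\lambda:A^3\to A$ such that the successor of a configuration $b$ is the word $b^+$ given by
\[
b^+_i=\lambda(b_{i-1},b_i,b_{i+1}),\qquad b_0=b_{L+1}=0.
\]
We use this formula for all admissible words. Let $b_{\mathrm{in}}$ and $b_{\mathrm{acc}}$ be the initial and the accepting configuration. The input is accepted if and only if the $M^L$-th successor of $b_{\mathrm{in}}$ is $b_{\mathrm{acc}}$.

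Form a directed graph with vertices $(j,b)$, where $0\le j\le M^L$ and $b\in A^L$. Its \emph{ordinary edges} go from $(j,b)$ to $(j+1,b^+)$, for $j<M^L$ and $b$ admissible. They increase $j$, and no two have the same source. So they form a forest, and each tree contains exactly one vertex without an outgoing edge. Add one \emph{special edge} from $(M^L,b_{\mathrm{acc}})$ to $(0,b_{\mathrm{in}})$. Its ends lie in the same tree if and only if the input is accepted. The first Betti number of the graph is therefore $1$ in that case, and $0$ otherwise. It is still true that no two edges have the same source.

\emph{Its realization in $\R^3$.} For a word $b$ put $[b]=\sum_ib_iM^{-i}$. Let $\delta=M^{-L}$ and $\eta=\delta^2/4$. Give the vertex $(j,b)$ the code $\delta(j+[b])/4$. The codes are distinct elements of $\eta\Z\cap I$, where $I=[0,1/2]$. For real $\alpha,\alpha'$ put
\[
C(\alpha,\alpha')=\bigl(\{\alpha\}\times I\times\{0\}\bigr)\cup\bigl(\{\alpha\}\times\{\alpha,\alpha'\}\times I\bigr)\cup\bigl(I\times\{\alpha,\alpha'\}\times\{\tfrac12\}\bigr).
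\]
Let $C$ be the union of these sets over all edges, where $\alpha$ and $\alpha'$ are the codes of the source and the target. The segments at height $1/2$ are disjoint, and correspond to the non-isolated vertices. The other three segments of an edge form a tree in the plane $x_1=\alpha$, which joins the segments of its two ends. The trees of different edges lie in different planes. So $C$ has the same first Betti number as the graph.

The set $C$ is a subcomplex of the cubical grid of mesh $\eta$. Let
\[
S=\{x\in\R^3\mid\dist(x,C)<\eta/4\}\subset(-1,1)^3.
\]
Consider the piecewise linear map $\R\to\R$ that collapses each interval $[i\eta-\eta/4,\,i\eta+\eta/4]$ to $i\eta$ and is linear in between. Applied to all three coordinates, it sends the $\eta/4$-neighbourhood of each closed cell into that cell. The cells and their neighbourhoods are convex, so the straight-line homotopy shows that $C\hookrightarrow S$ is a homotopy equivalence. It remains to write $S$ as $S(\varphi)$.

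\emph{Words of exponential length.} For $0\le i\le\ell$ let
\[
E_i=\bigl\{([a],[b],[c],[\lambda(a,b,c)],[o])\ \big|\ a,b,c,o\in A^{2^i}\bigr\}\subset[0,1]^5,
\]
where $\lambda$ is applied letter by letter. Let $d_i$ be the distance to $E_i$. Concatenation of words gives $E_{i+1}=E_i+\delta_iE_i$, where the constant $\delta_i=M^{-2^i}$ is computed by $i$ squarings. Hence
\begin{equation}\label{eqn:double}
d_{i+1}(z)=\min_{y,y'\in[0,1]^5}\Bigl(\|z-y-\delta_iy'\|+2\max\bigl(d_i(y),d_i(y')\bigr)\Bigr).
\end{equation}
Indeed, moving $y$ and $y'$ to nearest points of $E_i$ does not increase the right-hand side. Furthermore,
\begin{equation}\label{eqn:reuse}
\max\bigl(d_i(y),d_i(y')\bigr)=\max_{w\in[0,1]}\Bigl(d_i\bigl((1-w)y+wy'\bigr)-2w(1-w)\|y-y'\|\Bigr).
\end{equation}
The values $w=0,1$ give one inequality. The other holds because $d_i$ is $1$-Lipschitz and $\min(w,1-w)\le2w(1-w)$.

Substituting \eqref{eqn:reuse} into \eqref{eqn:double} expresses $d_{i+1}$ with a single occurrence of $d_i$. The function $d_0$ has an expression of constant size. So $d_\ell$ has an expression of size $O(\ell^2)$.

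\emph{The expression.} For $y\in\R^5$ put
\[
\chi(y)=|My_1-y_2|+|My_2-y_3|,\qquad\alpha(y)=\frac{y_5+\delta y_2}{4},\qquad\alpha'(y)=\frac{y_5+\delta+\delta y_4}{4}.
\]
Let $y\in E_\ell$ come from the words $a,b,c,o$. Then $\chi(y)\in\delta\Z$. Comparing digits shows that $\chi(y)=0$ if and only if $b$ is admissible and $a_i=b_{i-1}$, $c_i=b_{i+1}$ for all $i$. In that case $y_4=[b^+]$. Independently, $y_5$ takes the values $j\delta$ with $0\le j<M^L$. So the pairs $(\alpha(y),\alpha'(y))$ with $y\in E_\ell$ and $\chi(y)=0$ are exactly the codes of the ordinary edges.

The function $\dist(x,C(\alpha,\alpha'))$ has an expression of constant size, and is $1$-Lipschitz in $(\alpha,\alpha')$. Hence
\[
F(x,y)=\dist\bigl(x,C(\alpha(y),\alpha'(y))\bigr)+\chi(y)
\]
is $(2M+3)$-Lipschitz in $y$, and
\[
F_1(x):=\min_{y\in[0,1]^5}\bigl(F(x,y)+(2M+3)\,d_\ell(y)\bigr)=\min_{y\in E_\ell}F(x,y).
\]
Since $\delta>\eta/4$, we have $F_1(x)<\eta/4$ exactly when $x$ is at distance less than $\eta/4$ from the set of some ordinary edge. Let $F_2(x)$ be the distance from $x$ to the set of the special edge. The codes of its ends have programs of polynomial length, because $b_{\mathrm{in}}$ and $b_{\mathrm{acc}}$ vanish outside a prefix of polynomial length. Then $\varphi=\eta/4-\min(F_1,F_2)$ is computable in polynomial time, and $S(\varphi)=S$.
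\end{proof}

\subsection{Implementing Step 4: proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:upper}
Problem~\ref{prob:IH} belongs to $\EXPSPACE$.
\end{proposition}

\begin{proof}
We may replace $\FF$ by its prime field. Compactness of $X$ is a first-order sentence, so it can be tested in exponential space \cite{BKR,Renegar}. Assume that $X\subset\R^k$ is compact, and let $N$ be the length of the input.

We describe $O(N)$ successive computations. Each has input and output of length $2^{2^{O(N)}}$, and runs in space polynomial in $N$ and in the logarithm of that length. Recomputing intermediate results bit by bit, their composition runs in space $2^{O(N)}$. We use the fact that uniform parallel time is simulated by polynomially related space \cite{Borodin}.

First compute a stratifying family containing the input polynomials, as in \cite[\S5.4]{BPR}. There is one round for each $l=k,\ldots,1$, which starts from a family of non-zero polynomials in $\Z[X_1,\ldots,X_l]$. A substitution $X_j\mapsto X_j+a_jX_l$, for $j<l$, makes all their leading coefficients in $X_l$ constant. It is applied to the families of the earlier rounds too. A suitable vector $a$ is found by exhaustive search in $\{0,\ldots,D\}^{l-1}$, where $D$ is the sum of the degrees. We then add all derivatives with respect to $X_l$, and pass the non-zero principal subresultant coefficients of all pairs to the next round. A round raises a common bound on $k$, the number of polynomials, their degrees and their bit sizes to a fixed power. So all lengths are as claimed. The subresultant coefficients are determinants, and after a Kronecker substitution they are computable in polylogarithmic parallel time \cite{Berkowitz}.

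Next list the realizable sign conditions of the whole family. For $s$ polynomials of degree $d$ and bit size $\tau$, this takes parallel time $(\log\tau)(k\log(sd))^{O(1)}$ \cite[Part I, Proposition 4.1]{Renegar}. The realizations are the cells of a cylindrical decomposition. The closure of a cell is obtained by relaxing its strict inequalities \cite[Proposition 5.39]{BPR}, so the list determines the face poset. As all leading coefficients are constant, the cells contained in $X$ form a regular cell complex \cite{SS}. Thus $X$ is homeomorphic to the order complex $\mathcal K$ of its face poset. The simplices of $\mathcal K$ are chains of at most $k+1$ cells, and can be enumerated.

The set $X$ is a pseudomanifold of dimension $n$ if and only if $\mathcal K$ is pure of dimension $n$ and each $(n-1)$-simplex lies in exactly two $n$-simplices. Suppose that this is so, and stratify by the skeleta of $\mathcal K$. Intersection homology is then computed by the simplicial intersection chains of the barycentric subdivision \cite[\S3.3]{Friedman}. An $i$-simplex of the subdivision is \emph{allowable} if, for all $c\ge2$, it meets the $(n-c)$-skeleton of $\mathcal K$ in a set that is empty or has dimension at most $i-c+p(c)$. Let $N_i$ be the number of allowable $i$-simplices. Let $\rho_i$ be the rank of the boundary matrix restricted to them, and let $\rho_i'$ be the rank of its submatrix formed by the rows of the non-allowable $(i-1)$-simplices. Then
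\[
\dim\IH^p_i(X)=(N_i-\rho_i)-(\rho_{i+1}-\rho'_{i+1}).
\]
Ranks over a prime field are computable in polylogarithmic parallel time \cite{Mulmuley}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Proposition~\ref{prop:upper}. Let $\mathcal L\in\EXPSPACE$. Apply Proposition~\ref{prop:machine} to an input word, and then apply Theorem~\ref{thm:simulation} to the resulting expression. This produces, in polynomial time, a set $X$ with properties 1 and 3 and an integer $m$. The group $\IH^p_{m-1}(X)$ has dimension $1$ if the word belongs to $\mathcal L$, and dimension $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (b) is immediate from completeness. For (a), the space hierarchy theorem gives a language decidable in space $2^{2N}$ but not in space $O(2^N)$. Its reduction to Problem~\ref{prob:IH} produces instances of length at most $N^a$, for some constant $a$ and all large $N$. Take $\eps=1/a$.
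\end{proof}

\section{Conclusion and open problems}

We have determined the complexity of intersection homology of semi-algebraic sets for all intermediate perversities, in every characteristic other than $2$. Three cases lie outside our argument. The first is characteristic $2$, where passing to invariants under sign changes is not exact. The second is that of the zero and top perversities, for which Lemma~\ref{lem:tuning} is not available. On normal pseudomanifolds these perversities give ordinary cohomology and homology, and we do not expect Theorem~\ref{thm:main} to hold for them. The third is that of complex varieties, since our constructions rely on the order of the real line. It would be interesting to know for which perversities, if any, the intersection homology of complex projective varieties is $\EXPSPACE$-hard.

\end{document}
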